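\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Derivation of the Two Dimensional Focusing NLS Equation\\ without Stability or Energy Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the focusing cubic nonlinear Schr\"odinger equation in the plane from the dynamics of $N$ bosons with pair potential $c_NR_N^{-2}W(x/R_N)$, where $W$ is even, bounded and compactly supported and $R_N\to0$. We allow all sequences $c_N,R_N$ for which the effective coupling constant has a negative limit. This includes the potentials $N^{-1+2\beta}W(N^\beta x)$ for every $\beta>0$ and attraction of any strength, as well as the Gross--Pitaevskii regime $R_N=e^{-\lambda N}$, in which the coupling is renormalized. Point interactions are also covered. The only assumption on the initial state is complete condensation in some $\phi_0\in L^2(\R^2)$. Its energy may be infinite, and the Hamiltonian need not be stable of the second kind. We prove trace norm convergence of the reduced density matrix on the whole lifespan of the NLS solution. The main tool is a Kato smoothing estimate for the interacting dynamics which is uniform in $N$.
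\end{abstract}

\tableofcontents

\section{Introduction}

A two dimensional Bose gas with strong enough attraction can lower its energy by collapsing. A prepared condensate is nevertheless expected to follow the focusing nonlinear Schr\"odinger (NLS) equation for as long as that equation has a solution. In this paper we prove this for interactions of arbitrarily short range.

We begin with the model. Let $\Psi_t\in L^2_s(\R^{2N})$ be a normalized, permutation symmetric solution of
\begin{equation}\label{schroe}
i\partial_t\Psi_t=H_t\Psi_t,\qquad H_t=\sum_{j=1}^Nh_{t,j}+\sum_{j<k}V_N(x_j-x_k),
\end{equation}
where
\[
h_t=h^0+A_t,\qquad h^0=-\Delta+\Omega^2|x|^2,\qquad V_N(x)=c_NR_N^{-2}W(x/R_N).
\]
Here $\Omega\ge0$, and $A_t$ is a bounded external potential. The usual NLS scaling is $c_N=N^{-1}$, $R_N=N^{-\beta}$. Let $\gamma^{(1)}_\Psi=\mathrm{Tr}_{2,\dots,N}|\Psi\rangle\langle\Psi|$ be the reduced density matrix. We assume $\gamma^{(1)}_{\Psi_0}\to|\phi_0\rangle\langle\phi_0|$ and want to show $\gamma^{(1)}_{\Psi_t}\to|\phi_t\rangle\langle\phi_t|$, where
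\begin{equation}\label{nls}
i\partial_t\phi_t=h_t\phi_t+g|\phi_t|^2\phi_t .
\end{equation}
With $a=\int W$, the coupling constant $g$ is the limit of
\begin{equation}\label{gN}
g_N=\frac{Nc_Na}{d_N},\qquad d_N=1+\frac{ac_N}{4\pi}\ln\frac1{R_N}.
\end{equation}
The denominator accounts for repeated scattering of a pair. It tends to one in the NLS scaling, but not in the Gross--Pitaevskii regime $c_N=N^{-1}$, $R_N=e^{-\lambda N}$.

Let $a^*$ be the best constant in $\|\nabla u\|_2^2\|u\|_2^2\ge\frac{a^*}2\|u\|_4^4$. For $g<-a^*$, normalized solutions of \eqref{nls} can blow up \cite{weinstein}. In the NLS scaling with $a<-a^*$, stability of the second kind, $H_t\ge-CN$, also fails, and the energy gives no control of the interaction.

For repulsive potentials, \eqref{nls} was derived in \cite{kss} and, including the Gross--Pitaevskii regime, in \cite{jlp}. The focusing equation was first derived by Chen and Holmer \cite{chenholmer} and by Jeblick and Pickl \cite{jp}. The theorem of \cite{jp} assumes stability of the second kind, bounded energy per particle, a small energy variance, a polynomial rate of initial condensation and $\phi_t\in H^4$. Nam and Napi\'orkowski \cite{nn} obtained a norm approximation for $\beta<1$ under the condition $\int W^-<a^*$. The strongest results we know of are the following two.
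\begin{itemize}
\item Bo{\ss}mann, Dietze and Nam \cite{bdn} allow attraction of any strength, up to the blow-up time, for $\beta<3/2$.
\item Reichmann \cite{reichmann} allows all $\beta>0$, and also $R_N=e^{-N^s}$ with $s<1/4$, provided $\int W^-<a^*$. His proof uses the stability theorem of Junge and Visconti \cite{jv}.
\end{itemize}
Both works prove norm approximations with rates. Both require $\phi_0\in H^4$ and a uniform bound on the total kinetic energy of the excitations. For point interactions, Frank and Seiringer \cite{fs} recently found the large $N$ behavior of the ground state energy. A renormalized cubic term at exponentially small radii also appears in the dynamics of anyons \cite{lt}. We know of no derivation of the focusing equation in the Gross--Pitaevskii regime or from point interactions.

Our proof does not use the energy. Equation \eqref{nls} is $L^2$-critical, and its $L^2$ theory rests on a bound for $\int\|\phi_t\|_4^4\,dt$. We prove a many-body version of this bound: the time integral of $N|V_N|(x_1-x_2)$ is bounded uniformly in $N$ on the part of $\Psi_t$ in which only a small fraction of the particles lies outside a fixed orbital. The argument is an induction on the number of interacting particles. To estimate a collision of two particles, we decouple these two from the others. Restoring the coupling produces further collisions, whose effect is controlled by the induction hypothesis. Their total weight is small because few particles are excited.

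Several ingredients are taken from earlier work. Counting excited particles with projectors goes back to Pickl \cite{pickl}, and dynamics truncated in their number were used in \cite{nn,bdn}. Smoothing and Strichartz estimates for $N$ particles are known under $N$-dependent smallness conditions \cite{io,hong}. Space-time bounds entered the derivation of effective equations in \cite{km,fks,kss}. The few-body kernels of our appendix appear, at negative energies, in \cite{dft}, and the use of the scattering equation to identify $g$ is standard since \cite{esy}. The last step, a transport equation for de Finetti measures solved by a superposition principle, follows \cite{an,alr}; see also \cite{chps}. To our knowledge, the induction and the resulting uniform estimate are new.

\section{Main result}

We make the following assumptions.
\begin{itemize}
\item[(A1)] $W\in L^\infty(\R^2,\R)$ is even and compactly supported, $c_N>0$ and $R_N\to0$.
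\item[(A2)] $g_N\to g\in\R$. Either $g<0$, or else $a\ge0$ and $c_N(N+\ln(1/R_N))$ is bounded.
\item[(A3)] $\Omega\ge0$, and $A_t(x)$ is real, measurable and bounded on $[0,T]\times\R^2$ for every $T$.
\end{itemize}

\begin{remark}
\begin{enumerate}
\item For large $N$, (A2) implies
\begin{equation}\label{basic}
Nc_N\le C,\qquad c_N\ln(1/R_N)\le C,\qquad d_N\ge Nc_N/C .
\end{equation}
This is clear for $a\ge0$. If $g<0$, then $a<0<d_N\le1$ and $Nc_N|a|=|g_N|d_N$.
\item For every $\phi_0\in L^2$, equation \eqref{nls} has a unique maximal solution in $C([0,T^*),L^2)\cap L^4_{\rm loc}([0,T^*),L^4)$. This is the contraction argument of \cite{cw}, which only needs the local in time Strichartz estimates for $h^0$, see \cite{carles}. By the same estimates, a weakly continuous weak solution in $L^\infty_tL^2\cap L^4_tL^4$ coincides with this solution.
\end{enumerate}
\end{remark}

For $\mathcal E>0$, let $H^{\mathcal E}$ be the Hamiltonian of $N$ bosons in the plane with kinetic energy $\sum_j-\Delta_j$ and two-body point interactions \cite{dft}, parametrized so that the two-body ground state energy is $-\mathcal E$.

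\begin{theorem}\label{theo}
Let $\Psi_0\in L^2_s(\R^{2N})$ and $\phi_0\in L^2(\R^2)$ be normalized, and assume that $\gamma^{(1)}_{\Psi_0}\to|\phi_0\rangle\langle\phi_0|$ in trace norm. Let $\phi_t$, $0\le t<T^*$, be the maximal solution of \eqref{nls}.
\begin{enumerate}
\item (Short range potentials) Assume (A1)--(A3) and let $\Psi_t$ solve \eqref{schroe}. Then, for every $T<T^*$,
\begin{equation}\label{conv}
\lim_{N\to\infty}\ \sup_{0\le t\le T}\mathrm{Tr}\,\Big|\gamma^{(1)}_{\Psi_t}-|\phi_t\rangle\langle\phi_t|\Big|=0 .
\end{equation}
\item (Point interactions) Let $\Omega=0$, $A=0$ and $g<0$, and assume $N^{-1}\ln\mathcal E_N\to8\pi/g$. Then \eqref{conv} holds for $\Psi_t=\exp(-itH^{\mathcal E_N})\Psi_0$ and every $T<T^*$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $V_N=N^{-1+2\beta}W(N^\beta\cdot)$, part (a) holds with $g=a$ for every $\beta>0$ and every $W$ as in (A1). The trace norm convergence in \cite{jp} therefore needs none of the assumptions on stability, variance, energy, regularity or initial rate made there. The external potentials in assumption (A2) of \cite{jp} are bounded, and we also admit the harmonic trap.
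\item For $c_N=N^{-1}$, $R_N=e^{-\lambda N}$ and $a<0$ we obtain
\[
g=\frac{a}{1+a\lambda/(4\pi)},\qquad 0<\lambda<\frac{4\pi}{|a|}.
\]
This is the whole focusing range. At the endpoint $g$ tends to $-\infty$, and beyond it \eqref{gN} is positive. We do not treat larger $\lambda$.
\item If $\Omega=0$, $A=0$ and $-a^*<g<0$, then $T^*=\infty$ \cite{dodson}. In part (b), the threshold $g=-a^*$ corresponds to $\mathcal E_N\approx e^{-8\pi N/a^*}$, in agreement with \cite{fs}.
\item The proof gives no rate of convergence and no norm approximation. It does not extend the Sobolev trace norm statement of \cite{jp}; under our hypotheses the kinetic energy can be infinite. Anharmonic unbounded traps, which are partly covered in \cite{reichmann}, are not included.
\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{theo} (a)}

\begin{notation}
\begin{enumerate}
\item We take $N$ large and drop it as an index. Put $b=Nc$ and
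\[
v(x)=R^{-1}|W(x/R)|^{1/2},\qquad w(x)=b\,\mathrm{sgn}(W(x/R))\,v(x).
\]
Then $NV=vw$ and $\|v\|_2+\|w\|_2\le C$.
\item $f_{jk}$ is multiplication by $f(x_j-x_k)$. We put $V_Y=V_{jk}$ for $Y=\{j,k\}$, and $V_Y=0$ for $|Y|=1$. For a set $B$ of particles, $H_B$ is the part of $H_t$ which involves only these particles.
\item Fix $C_W\ge1$ with $v\le C_WR^{-1}\one_{|x|\le C_WR}$. A real even function $f$ is \emph{admissible} if $|f|\le C_Wr^{-1}\one_{|x|\le C_Wr}$ for some $r>0$.
\item We fix $T>0$ and a normalized $\psi\in C_c^\infty(\R^2)$. Constants $C$ depend only on $W$, $\Omega$ and the sequences $c_N,R_N$. Constants $K$ may also depend on $\psi$, $T$, $A$ and on test functions. Neither depends on $N$ or $\Psi_0$.
\end{enumerate}
\end{notation}

\begin{definition}
Let $p_j=|\psi\rangle\langle\psi|$ act on particle $j$, and put $q_j=1-p_j$. For $X\subset\{1,\dots,N\}$ let
\[
q_X=\prod_{j\in X}q_j,\qquad \cN_X=\sum_{j\notin X}q_j .
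\]
We abbreviate $\cN_{\{1\}}$ and $\cN_{\{1,2\}}$ by $\cN_1$ and $\cN_{12}$.
\end{definition}

The orbital $\psi$ does not depend on time. Since $\|f_{jk}p_j\|\le\|f\|_2\|\psi\|_\infty$, we have the operator norm bounds
\begin{equation}\label{pbounds}
\|[h_{t,j},p_j]\|+\|v_{jk}p_j\|+\|v_{jk}(1-q_jq_k)\|\le K ,
\end{equation}
and the same with $w$ in place of $v$.

\begin{definition}
Let $\mathcal B$ be the closed unit ball of $L^2(\R^2)$ with the weak topology. For $\epsilon>0$ put
\[
\sn(u)=1-|\langle\psi,u\rangle|^2,\qquad \mathcal O=\{u\in\mathcal B:\sn(u)<\epsilon\}.
\]
For a function $F$, let $F_k=F(\cN_{\{1,\dots,k\}}/N)$. Choose an orthonormal basis $e_0=\psi,e_1,\dots$ of $C_c^\infty$ functions whose span is a core for $h^0$. For $u\in L^2\cap L^4$, define the NLS vector field $\mathcal X_t(u)$ by its coordinates
\[
\langle e_j,\mathcal X_t(u)\rangle=-i\langle h_te_j,u\rangle-ig\langle e_j,|u|^2u\rangle .
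\]
\end{definition}

We write $\langle O\rangle=\langle\Psi_t,O\Psi_t\rangle$. The next lemma describes the limit of the dynamics near $\psi$, for arbitrary normalized symmetric initial data.

\begin{lemma}\label{transport}
There is an $\epsilon>0$, independent of $\psi$, $T$ and $A$, with the following property. Every subsequence of particle numbers has a further subsequence for which there are phase invariant measures $\mu_t$ on $\mathcal O$, of mass at most one, such that:
\begin{enumerate}
\item For $k\ge0$, compact operators $J$ on the first $k$ particles and $F\in C_c([0,\epsilon))$,
\[
\langle JF_k\rangle\to\int\langle u^{\otimes k},Ju^{\otimes k}\rangle F(\sn(u))\,d\mu_t(u)\quad\text{uniformly in }t\in[0,T].
\]
The map $t\mapsto\int\Gamma\,d\mu_t$ is continuous for $\Gamma\in C_c(\mathcal O)$. If $\gamma^{(1)}_{\Psi_0}\to|\phi_0\rangle\langle\phi_0|$ with $\phi_0\in\mathcal O$ normalized, then $\mu_0$ is the uniform probability measure on $\{e^{i\vartheta}\phi_0\}$.
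\item $\int_0^T\int\|u\|_4^4\,d\mu_t(u)\,dt<\infty$.
\item Let $\Gamma$ be a function of finitely many coordinates $\langle e_j,u\rangle$ which is $C^1$ in the real sense and vanishes for $\sn(u)\ge\epsilon/2$. Then, in the sense of distributions on $(0,T)$,
\begin{equation}\label{liouville}
\frac d{dt}\int\Gamma\,d\mu_t=\int D\Gamma(u)[\mathcal X_t(u)]\,d\mu_t(u).
\end{equation}
\end{enumerate}
\end{lemma}

The lemma is proved in Section \ref{sec:transport}. To deduce the theorem, we use the superposition principle in $\R^\infty$ \cite[Theorem 7.1]{at}, which states the following. Let $\nu_t$ be a weakly continuous family of Borel probability measures on $\R^\infty$, and let $\mathsf c_t(y)$ be a Borel vector field with $\int_0^T\int|\mathsf c_t^j|\,d\nu_t\,dt<\infty$ for each $j$. Suppose that $\frac d{dt}\int G\,d\nu_t=\int\mathsf c_t\cdot\nabla G\,d\nu_t$ in distributions, for all bounded $C^1$ functions $G$ of finitely many coordinates with bounded derivative. Then $\nu_t$ is the law of $y_t$ under a probability measure on curves whose coordinates are absolutely continuous and satisfy $\dot y_t=\mathsf c_t(y_t)$ almost everywhere.

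\begin{proof}[Proof of Theorem \ref{theo} (a)]
The map $t\mapsto\phi_t\in L^2$ is uniformly continuous on $[0,T]$, and $\epsilon$ does not depend on $\psi$. We can therefore cut $[0,T]$ into finitely many intervals, on each of which $\sn(\phi_t)<\epsilon/4$ for a suitable $\psi$. The conclusion at the end of one interval is the hypothesis for the next, so we may assume that there is only one interval. It suffices to prove \eqref{conv} along the subsequences given by Lemma \ref{transport}.

Take a smooth $0\le F\le1$ which equals $1$ on $(-\infty,\epsilon/4]$ and $0$ on $[\epsilon/2,\infty)$. Splitting into real and imaginary parts, define the continuous map
\[
\iota:\mathcal B\to\R^\infty,\qquad \iota(u)=F(\sn(u))\big(1,\langle e_0,u\rangle,\langle e_1,u\rangle,\dots\big).
\]
Where $F(\sn(u))>0$, it has a continuous inverse. Where $F(\sn(u))=0$, both $\iota$ and $D\iota$ vanish. Put $\mathsf c_t(\iota(u))=D\iota(u)[\mathcal X_t(u)]$ if $F(\sn(u))>0$ and $u\in L^4$, and $\mathsf c_t=0$ at all other points. Let
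\[
\nu_t=\iota_\#\mu_t+(1-\mu_t(\mathcal O))\delta_0 .
\]
We have $|\langle e_j,\mathcal X_t(u)\rangle|\le K_j(1+\|u\|_4^3)$. Hence Lemma \ref{transport}, with $\Gamma=G\circ\iota-G(0)$, gives the hypotheses of the superposition principle.

Almost every curve $y_t$ stays in the compact set $\iota(\mathcal B)$ and starts at $\iota(e^{i\vartheta}\phi_0)$ for some $\vartheta$. Before its first coordinate vanishes, $y_t=\iota(u_t)$ with $u_t$ weakly continuous. By Lemma \ref{transport} (b) and Fubini's theorem, $u\in L^4_tL^4$ for almost every curve. The quotient rule gives $\frac d{dt}\langle e_j,u_t\rangle=\langle e_j,\mathcal X_t(u_t)\rangle$. So $u_t$ is a weak solution of \eqref{nls}, and $u_t=e^{i\vartheta}\phi_t$ by uniqueness. The first coordinate of $y_t$ then equals $F(\sn(\phi_t))=1$, and by continuity it never vanishes.

Thus $\mu_t$ is a probability measure on $\{e^{i\vartheta}\phi_t\}$. The operators $J_t=|\phi_t\rangle\langle\phi_t|$ form a norm compact family, so Lemma \ref{transport} (a) yields
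\[
\langle\phi_t,\gamma^{(1)}_{\Psi_t}\phi_t\rangle\ge\langle J_tF_1\rangle\to1
\]
uniformly in $t$. This proves \eqref{conv}, because $\mathrm{Tr}\,|\gamma-|\phi\rangle\langle\phi||\le(8(1-\langle\phi,\gamma\phi\rangle))^{1/2}$ for every density matrix $\gamma$.
\end{proof}

\subsection{Space-time estimates}

Consider a finite set $X$ of \emph{free} particles, each evolving with $h^0$, together with an independent system which has an arbitrary unitary propagator. Let $U(t,s)$ be the product propagator. Let $I$ be an interval with $|I|\le\tau_0=(1+2\Omega)^{-1}$, let $t_0$ be either of its endpoints, and put
\[
(\cG S)_t=-i\int_{t_0}^tU(t,s)S_s\,ds .
\]
The norms $\|\cdot\|_{L^p_t}$ refer to Hilbert space valued functions on $I$. The following few-body estimates are proved in the appendix. Their constants depend neither on $X$ nor on the independent system.

\begin{lemma}\label{few}
Let $f,f'$ be admissible, and let $\{i,j\}\ne\{k,l\}$ be pairs of free particles.
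\begin{enumerate}
\item $\|f_{ij}U(\cdot,t_0)\Phi\|_{L^2_t}\le C\|\Phi\|$. Consequently, $\|f_{ij}\cG S\|_{L^2_t}\le C\|S\|_{L^1_t}$ and $\|\cG f_{ij}S\|_{L^\infty_t}\le C\|S\|_{L^2_t}$.
\item $\|f_{ij}\cG f'_{kl}S\|_{L^2_t}\le C\|S\|_{L^2_t}$.
\item $\|v_{ij}\cG V_{ij}S\|_{L^2_t}\le C\|v_{ij}S\|_{L^2_t}$.
\item If $\Phi=\Phi^0+\cG V_{ij}\Phi$, then $\|w_{ij}\Phi\|_{L^2_t}\le C\|v_{ij}\Phi^0\|_{L^2_t}$. If $|I|\le e^{-N^3}$, the constant may be replaced by $C(b+N^{-2})$.
\end{enumerate}
\end{lemma}

\begin{definition}
A \emph{truncated system} $(X,B,M)$ consists of disjoint finite sets $X,B$ of particles, with $|B|\le N$, and an integer $M$. Its Hilbert space is the range of $\Pi=\one(\sum_{l\in B}q_l\le M)$ in $L^2(\R^2)^{\otimes(X\cup B)}$, without any symmetry condition. Its generator is $\sum_{j\in X}h^0_j+\Pi H_B\Pi$. On this Hilbert space we define, for $j\in X$,
\[
\sB_j\Phi=\big(N^{-1/2}v_{jl}\Phi\big)_{l\in B},\qquad \sB\Phi=\big(N^{-1}w_{lm}\Phi\big)_{\{l,m\}\subset B},
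\]
with values in the corresponding $\ell^2$ direct sums. The adjoints contain the projection $\Pi$; for example, $\sB_j^*Z=N^{-1/2}\Pi\sum_lv_{jl}Z_l$.
\end{definition}

The propagator exists because $h_t$ is a bounded perturbation of $ph^0p+qh^0q$, which commutes with $p$. The particles in $X$ are free in the above sense. The next lemma is the key estimate.

\begin{lemma}\label{induction}
For every $\eta>0$ below a threshold which is independent of $\psi$, $T$ and $A$, there is a $\tau\in(0,\tau_0]$ such that the following holds. Take a truncated system with $M\le\eta^2N$, an interval $I\subset[0,T]$ with $|I|\le\tau$, either endpoint $t_0$, an admissible $f$ and distinct $i,j\in X$. Then $\Phi=U(\cdot,t_0)\Phi_0+\cG f_{ij}S$ satisfies
\begin{equation}\label{ind}
\|\sB\Phi\|_{L^2_t}+\|\sB_j\Phi\|_{L^2_t}\le\eta^{1/2}\big(\|\Phi_0\|+\|S\|_{L^2_t}\big).
\end{equation}
If $X=\{j\}$, the same holds with $S=0$. Moreover, for $\mathsf A\in\{\sB,\sB_j\}$,
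\begin{equation}\label{dual}
\|f_{ij}\cG\mathsf A^*Z\|_{L^2_t}\le\eta^{1/2}\|Z\|_{L^2_t},\qquad \|\cG\mathsf A^*Z\|_{L^\infty_t}\le\eta^{1/2}\|Z\|_{L^2_t}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{dual} are the adjoints of \eqref{ind} with the direction of time reversed. We prove \eqref{ind} by induction on $|B|$, for all $X$, $M$, $f$, $I$ and $t_0$ at once. The case $B=\emptyset$ is trivial. We choose $\tau$ so small that $K\sqrt\tau\le\eta$ for the constants $K$ below, which come from \eqref{pbounds} and the bound on $A$. Put
\[
s=\|\Phi_0\|+\|S\|_{L^2_t},\qquad r_l^2=\frac1N\sum_{k\in B\setminus\{l\}}\|w_{lk}\Phi\|_{L^2_t}^2 .
\]
Then $\|\Phi\|_{L^\infty_t}\le Cs$ by Lemma \ref{few} (a), and $N^{-1}\sum_lr_l^2=2\|\sB\Phi\|_{L^2_t}^2$. These quantities are finite since $w$ is bounded.

Let $Y\subset B$ have one or two elements. We make these particles free, and denote by primes the objects of the system $(X\cup Y,B\setminus Y,M-|Y|)$. We have $q_Y\Pi=q_Y\Pi'$, and $\Pi'$ commutes with all operators on $X\cup Y$. Applying $q_Y$ to the equation for $\Phi$ therefore gives
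\begin{equation}\label{remove}
q_Y\Phi=U'(\cdot,t_0)q_Y\Phi_0+\cG'\Big(f_{ij}q_YS+\sum_{l\in Y}\sB_l'^{\,*}Z^l+E+V_Y\Pi'(1-q_Y)\Phi+V_Yq_Y\Phi\Big),
\end{equation}
where
\begin{align*}
Z^l&=\big(N^{-1/2}q_{Y\setminus\{l\}}w_{lk}\Phi\big)_{k\in B\setminus Y},\\
E&=\Pi'\Big[\sum_{l\in Y}(q_Yh_{t,l}-h^0_lq_Y)-\sum_{l\in Y}\sum_{k\in B\setminus Y}q_{Y\setminus\{l\}}p_lV_{lk}-(1-q_Y)V_Y\Big]\Phi .
\end{align*}
By $NV=vw$, \eqref{pbounds} and the Cauchy--Schwarz inequality,
\[
\|Z^l\|_{L^2_t}\le r_l,\qquad \|E\|_{L^1_t}\le C\eta\Big(s+\sum_{l\in Y}r_l\Big).
\]

Let $Y=\{l,m\}$. Lemma \ref{few} (d) removes the last term of \eqref{remove}. To the other terms, multiplied by $v_{lm}$, we apply in order Lemma \ref{few} (a), Lemma \ref{few} (b), the induction hypothesis \eqref{dual}, Lemma \ref{few} (a) and Lemma \ref{few} (c). By \eqref{pbounds}, both $v_{lm}(1-q_Y)\Phi$ and $w_{lm}(1-q_Y)\Phi$ have $L^2_t$-norm at most $C\eta s$. We obtain
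\[
\|w_{lm}\Phi\|_{L^2_t}\le C\Big(\|q_Y\Phi_0\|+\|q_YS\|_{L^2_t}+\eta s+\eta^{1/2}(r_l+r_m)\Big).
\]
On the range of $\Pi$ we have $\sum_{\{l,m\}}q_lq_m\le\eta^4N^2$. Squaring and summing over pairs gives
\[
\|\sB\Phi\|_{L^2_t}\le C\eta s+C\eta^{1/2}\|\sB\Phi\|_{L^2_t}.
\]
Hence $\|\sB\Phi\|_{L^2_t}\le C\eta s$ for small $\eta$.

Now let $Y=\{l\}$, so that $V_Y=0$. Since $\{j,l\}\ne\{i,j\}$, the same estimates give
\[
\|v_{jl}\Phi\|_{L^2_t}\le C\Big(\|q_l\Phi_0\|+\|q_lS\|_{L^2_t}+\eta s+\eta^{1/2}r_l\Big).
\]
Using $\sum_lq_l\le\eta^2N$, we find $\|\sB_j\Phi\|_{L^2_t}\le C\eta s+C\eta^{1/2}\|\sB\Phi\|_{L^2_t}\le C\eta s$. The constant $C$ does not depend on $|B|$ or $\eta$. The induction closes once $2C\eta\le\eta^{1/2}$.
\end{proof}

We now pass to the true dynamics. From here on $M=\lfloor\eta^2N\rfloor$, where $\eta$ is fixed in the next proof, independently of $\psi$, $T$ and $A$. Put
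\[
\rho(t)=1+\|w_{12}\one(\cN_{12}\le M/2)\Psi_t\| .
\]

\begin{lemma}\label{local}
Let $\Psi_t$ be any normalized symmetric solution of \eqref{schroe}.
\begin{enumerate}
\item $\int_0^T\rho(t)^2dt\le K$.
\item For admissible $f$, and with $K$ independent of $f$,
\[
\int_0^T\|f_{12}\one(\cN_{12}\le M/3)\Psi_t\|^2dt\le K(1+\|f\|_\infty/N)^2 .
\]
\item Let $\chi\in C_c^\infty(\R^2)$, and let $P_n$ project onto $e_0,\dots,e_n$. With $(1-P_n)\chi$ acting on particle $1$,
\[
\lim_{n\to\infty}\limsup_{N\to\infty}\int_0^T\|(1-P_n)\chi\,\one(\cN_1\le M/3)\Psi_t\|^2dt=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first localize the equation. Let $X$ be $\{1\}$ or $\{1,2\}$, and let $B$ be its complement. For integers $0\le y<x\le M$, let $F$ equal $1$ on $[0,y]$, vanish on $[x,\infty)$ and be linear in between. Put $L=N/(x-y)$ and $\Theta=F(\cN_X)\Psi$. For $Y\subset B$ with $|Y|\le2$, let
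\[
\Lambda_Y=F(\cN_X)-F(\cN_{X\cup Y}+|Y|).
\]
This operator has norm at most $2L/N$. It vanishes on the range of $q_Y$, and also where $\cN_{X\cup Y}>x$. The term subtracted in its definition commutes with all operators on $X\cup Y$. Hence, in the truncated system $(X,B,M)$,
\begin{equation}\label{loceq}
i\partial_t\Theta=\Big(\sum_{j\in X}h^0_j+\Pi H_B\Pi\Big)\Theta+V_X\Theta+\sum_{j\in X}\sB_j^*Z^j+\sB^*Z+E,
\end{equation}
where
\begin{align*}
Z^j&=\big(N^{-1/2}w_{jk}F(\cN_{X\cup\{k\}}+1)\Psi\big)_{k\in B},\qquad Z=-\big(v_{kl}\Lambda_{\{k,l\}}\Psi\big)_{\{k,l\}\subset B},\\
E&=\sum_{j\in X}A_t(x_j)\Theta+\Pi\Big(\sum_{k\in B}[\Lambda_{\{k\}},h_{t,k}]+\sum_{j\in X,\,k\in B}\Lambda_{\{k\}}V_{jk}+\sum_{\{k,l\}\subset B}\Lambda_{\{k,l\}}V_{kl}\Big)\Psi .
\end{align*}
Since $F$ is nonincreasing, $F(\cN_{X\cup\{k\}}+1)\le F(\cN_{\{j,k\}})$, and both operators commute with $w_{jk}$. By the symmetry of $\Psi$ and \eqref{pbounds}, we have at each time
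\begin{equation}\label{sources}
\|Z^j\|\le\|w_{12}F(\cN_{12})\Psi\|,\qquad \|Z\|\le KL,\qquad \|E\|\le KL\big(1+\|w_{12}\one(\cN_{12}\le x+2)\Psi\|\big).
\end{equation}

(a) Take $X=\{1,2\}$, and let $\sigma(x)$ be the norm of $w_{12}\one(\cN_{12}\le x)\Psi$ in $L^2$ of $[0,T]$. Cut $[0,T]$ into at most $KL(1+\sigma(x+2))$ intervals $I$ with $|I|\le\tau$ and $\|E\|_{L^1(I)}\le1$. On each of them, Lemma \ref{few} (a) and (d), \eqref{dual} and \eqref{sources} give
\[
\|w_{12}\Theta\|_{L^2(I)}\le C\big(1+KL|I|^{1/2}\big)+C\eta^{1/2}\|w_{12}\Theta\|_{L^2(I)} .
\]
We fix $\eta$ so that $C\eta^{1/2}\le1/2$. Absorbing the last term and summing the squares yields
\begin{equation}\label{sqrt}
\sigma(y)^2\le KL^2\big(1+\sigma(x+2)\big).
\end{equation}

To iterate this, we need the crude bound $\sigma(N)\le Ke^{CN^3}$. If $b\ge N^{-2}$, it follows from $\|w\|_\infty\le C/R$ and $\ln(1/R)\le CN/b$. If $b<N^{-2}$, regard all $N$ particles as free and all potentials other than the trap as sources. On an interval of length at most $e^{-N^3}$, Lemma \ref{few} (a), (b) and (d) and symmetry give
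\[
\|w_{12}\Psi\|_{L^2_t}\le CN^{-2}\big(1+KNe^{-N^3}+N\|w_{12}\Psi\|_{L^2_t}\big).
\]
So $\|w_{12}\Psi\|_{L^2_t}\le1$ for large $N$, and the crude bound follows by summing over intervals.

Put $x_0=\lceil M/2\rceil$ and $x_n=x_{n-1}+\lfloor M/(4n^2)\rfloor$ for $n\le n_*=\lceil3\log_2N\rceil$. Then $x_n\le M$. Inequality \eqref{sqrt} with $y=x_{n-1}$ and $x=x_n-2$ gives $1+\sigma(x_{n-1})\le Kn^2(1+\sigma(x_n))^{1/2}$. Therefore
\[
1+\sigma(x_0)\le\Big(\prod_{n=1}^{n_*}(Kn^2)^{2^{1-n}}\Big)\big(1+Ke^{CN^3}\big)^{2^{-n_*}}\le K .
\]

(b) From now on take $y=\lceil M/3\rceil$ and $x=\lfloor M/2\rfloor-2$. Then all three quantities in \eqref{sources} are at most $K\rho(t)$. Let $X=\{1,2\}$ and apply Duhamel's formula to \eqref{loceq} on intervals of length $\tau$. By Lemma \ref{few} (a),
\[
\|f_{12}\cG V_{12}\Theta\|_{L^2_t}\le C\|f\|_\infty N^{-1}\|w_{12}\Theta\|_{L^2_t}\le K\|f\|_\infty/N .
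\]
The other terms are bounded by $K$, by Lemma \ref{few} (a), \eqref{dual} and part (a).

(c) The operator $\mathcal Tu=\chi e^{-ith^0}u$ from $L^2(\R^2)$ to $L^2([0,\tau_0]\times\R^2)$ is compact. Indeed, $\mathcal{TT}^*$ has the kernel $\chi e^{-i(t-s)h^0}\chi$. Its part with $|t-s|\ge\delta$ is bounded and compactly supported, hence Hilbert--Schmidt, and the remaining part has norm $O(\delta)$. Thus $\|(1-P_n)\mathcal T\|\to0$.

Let $X=\{1\}$, and cut $[0,T]$ into $m$ intervals $I$ with $\int_I\rho^2\le K/m$. Since $\rho\ge1$, they are shorter than $\tau$ for large $m$. By \eqref{loceq} and \eqref{dual}, $\|\Theta_t-U(t,t_0)\Theta_{t_0}\|\le Km^{-1/2}$ on each $I$. The integral in (c) is therefore at most $K/m+2m\|(1-P_n)\mathcal T\|^2$. Let $n\to\infty$ and then $m\to\infty$.
\end{proof}

\subsection{Proof of Lemma \ref{transport}}\label{sec:transport}

Put $\epsilon=\eta^2/4$. In Steps 1, 3 and 4, $F\in C_c^\infty([0,\epsilon))$ is real and $X=\{1,\dots,k\}$.

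\medskip\noindent\emph{Step 1: Time derivatives.}
Suppose that an operator $G$ satisfies $G=G\one(\cN_{X'}\le\epsilon N)$, where $j,l\in X'$ and $|X'|\le k+2$. This cutoff commutes with $V_{jl}$ and implies $\cN_{\{j,l\}}\le M/3$ for large $N$. Hence
\begin{equation}\label{cs}
|\langle G\,NV_{jl}\rangle|\le\|v_{jl}G^*\Psi_t\|\,\rho(t).
\end{equation}
Let $J=|\xi\rangle\langle\omega|$, with $\xi,\omega$ in the domain of $H_X$. Put
\[
\|\omega\|_*=\|\omega\|+\max_j\operatorname*{ess\,sup}_{x_j}\|\omega\|_{L^2(dx_i,\,i\ne j)} .
\]
Then $\|v_{jl}J^*\|+\|v_{jl}J\|\le C\|\xi\|_*\|\omega\|_*$ for $j\in X$ and $l\notin X$. We claim that
\begin{equation}\label{bbgky}
\begin{split}
i\partial_t\langle JF_k\rangle={}&\langle[J,H_X]F_k\rangle+\sum_{j=1}^k\langle[J,NV_{j,k+1}]F_{k+1}\rangle\\
&-\langle J[p_{k+1},h_{t,k+1}]F'_{k+1}\rangle-\langle J[p_{k+1},NV_{k+1,k+2}]F'_{k+2}\rangle+\mathcal R ,
\end{split}
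\end{equation}
where $|\mathcal R|\le K\|\xi\|_*\|\omega\|_*\rho(t)/N$.

Indeed, for $Y$ disjoint from $X$ with $|Y|\le2$, Taylor's formula gives
\[
F_k=F\Big(\frac{\cN_{X\cup Y}+|Y|}N\Big)-\frac1NF'\Big(\frac{\cN_{X\cup Y}}N\Big)\sum_{l\in Y}p_l+\frac1{N^2}(1-q_Y)\mathcal R_Y .
\]
Here $\mathcal R_Y$ is a function of $\cN_{X\cup Y}$ and the $q_l$, $l\in Y$, which is bounded by $K$ and vanishes for $\cN_{X\cup Y}>\epsilon N$. We insert this into the commutators of $JF_k$ with $h_{t,l}$ and $V_{lm}$ for $l,m\notin X$. In the commutators with $V_{jl}$ for $j\in X$ and $l\notin X$, we use $F_k=F(\cN_{X\cup\{l\}}/N)+O(1/N)$. Symmetry gives the displayed terms. The remainders are bounded by \eqref{pbounds}, \eqref{cs} and the complex conjugate of \eqref{cs}. The same bounds show that
\begin{equation}\label{rough}
\big|i\partial_t\langle JF_k\rangle-\langle[J,H_X]F_k\rangle\big|\le K\|\xi\|_*\|\omega\|_*\rho(t).
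\end{equation}

We call $J$ \emph{smooth} if $\xi=\bigotimes\xi_j$ and $\omega=\bigotimes\omega_j$ with $\xi_j,\omega_j\in C_c^\infty$. In this case, by \eqref{cs}, the pair potentials in $H_X$ contribute only $O(\rho/N)$ to \eqref{bbgky}, and $|\partial_t\langle JF_k\rangle|\le K\rho(t)$.

\medskip\noindent\emph{Step 2: Proof of (a) and (b).}
By Step 1 and Lemma \ref{local} (a), the functions $t\mapsto\langle JF_k\rangle$ are equicontinuous for smooth $J$ and $F$. By the Arzel\`a--Ascoli theorem, a diagonal argument and density, they converge uniformly along a subsequence, for all $k$, all compact $J$ and all $F\in C_c([0,\epsilon))$.

Fix $t$. The weak quantum de Finetti theorem \cite[Theorem 2.2]{lnr} provides a further subsequence and a phase invariant probability measure $\mu$ on $\mathcal B$ such that $\langle J\rangle\to\int\langle u^{\otimes k},Ju^{\otimes k}\rangle d\mu$ for all $k$ and all compact $J$. By symmetry,
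\[
\langle J(1-\cN_X/N)^m\rangle=\langle Jp_{k+1}\cdots p_{k+m}\rangle+O(1/N).
\]
Approximating $F$ by polynomials, we obtain the limit in (a) with $\mu_t=\mu|_{\mathcal O}$. By the Stone--Weierstrass theorem and phase invariance, these limits determine $\mu_t$ and give its continuity in $t$. If $\Psi_0$ condenses in $\phi_0$, then $\int|\langle\phi_0,u\rangle|^2d\mu=1$ at $t=0$. This identifies $\mu_0$ and proves (a).

Let $f=r^{-1}\one_{|x|\le r}$, $0\le F\le1$ and $J=f_{12}Pf_{12}$, where $P$ is a finite rank projection on two particles. Lemma \ref{local} (b) gives $\limsup_N\int_0^T\langle JF_2\rangle dt\le K$. Letting $P$ and $F$ increase to $1$, we find
\[
\int_0^T\!\!\int\Big(r^{-2}\iint_{|x-y|\le r}|u(x)|^2|u(y)|^2dx\,dy\Big)d\mu_t\,dt\le K .
\]
Fatou's lemma as $r\to0$ proves (b).

\medskip\noindent\emph{Step 3: The coupling constant.}
Let $\theta\in C_c^\infty((0,T))$, let $k\ge2$ and let $J$ be smooth. We show that
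\begin{equation}\label{pairlimit}
\int\theta\,\langle JF_k\,NV_{12}\rangle dt\to g\iint\theta\,F(\sn(u))\,\langle u^{\otimes k},\xi\rangle\,\langle\omega_1\omega_2,u^2\rangle\prod_{j\ge3}\langle\omega_j,u\rangle\,d\mu_t\,dt .
\end{equation}
For a function $\zeta$ on $\R^2$, put
\[
\omega^\zeta=\zeta(x_1-x_2)\,(\omega_1\omega_2)\Big(\frac{x_1+x_2}2\Big)\prod_{j\ge3}\omega_j(x_j).
\]
Since $\|v_{12}\omega-\omega^v\|\le KR$, we may replace $\langle JF_kNV_{12}\rangle$ by $\langle\,|\xi\rangle\langle\omega^{NV}|F_k\rangle$, with an error $KR\rho(t)$.

Fix $\kappa\ge1$, and let $G_\kappa$ be the Green function of $-2\Delta+\kappa^2$. With the operator $D$ of Lemma \ref{twobody}, put
\[
\Xi=v\,(1+D(-\kappa^2))^{-1}w,\qquad \zeta=G_\kappa*\Xi .
\]
Then $\Xi=NV-V\zeta$, and so
\begin{equation}\label{scatt}
(-2\Delta+V)\zeta=NV-\kappa^2\zeta .
\end{equation}
The function $\Xi$ is supported in $|x|\le CR$. By Lemma \ref{twobody}, $\|\Xi\|_1\le C$ and $\int\Xi\to g$. Hence $\zeta\to gG_\kappa$ in $L^2$ as $N\to\infty$, and $\|(1+|x|^2)\zeta\|_2\le C/\kappa$. In particular, $\|\omega^\zeta\|_*\le K/\kappa$. Here and below $K$ does not depend on $\kappa$.

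Separating the center of mass of particles $1$ and $2$ and using \eqref{scatt}, we get
\[
H_X\omega^\zeta=\omega^{NV}-\kappa^2\omega^\zeta+\sum_{\{i,j\}\ne\{1,2\}}V_{ij}\omega^\zeta+\mathcal R',\qquad \|\mathcal R'\|\le K/\kappa .
\]
In the sum, $\|v_{ij}\omega^\zeta\|\le K/\kappa$, because one of the indices is at least $3$. We apply \eqref{rough} to the operator $|\xi\rangle\langle\omega^\zeta|$, multiply by $\theta$ and integrate by parts in $t$. The terms coming from the above sum and from $H_X\xi$ are $O(\rho/\kappa)$ by \eqref{cs}. This leaves
\[
\Big|\int\theta\,\big\langle\,|\xi\rangle\langle\omega^{NV}-\kappa^2\omega^\zeta|\,F_k\big\rangle\,dt\Big|\le K/\kappa .
\]
As $N\to\infty$, part (a) identifies the limit of the term with $\kappa^2\omega^\zeta$. It is the right side of \eqref{pairlimit}, with $\langle\omega_1\omega_2,u^2\rangle$ replaced by
\[
\iint\kappa^2G_\kappa(x-y)\,\overline{(\omega_1\omega_2)\big(\tfrac{x+y}2\big)}\,u(x)u(y)\,dx\,dy .
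\]
Since $\kappa^2G_\kappa$ is an approximate identity, this expression is bounded on $\mathcal B$ and tends to $\langle\omega_1\omega_2,u^2\rangle$ as $\kappa\to\infty$. This proves \eqref{pairlimit}.

\medskip\noindent\emph{Step 4: The cubic term.}
For smooth $J$ and $k\ge1$, we show that
\begin{equation}\label{cubic}
\int\theta\,\langle JF_{k+1}NV_{1,k+1}\rangle dt\to g\iint\theta\,F(\sn(u))\,\langle u^{\otimes k},\xi\rangle\,\langle\omega_1,|u|^2u\rangle\prod_{j\ge2}\langle\omega_j,u\rangle\,d\mu_t\,dt .
\end{equation}
Take a real $\chi\in C_c^\infty$ which equals one near the support of $\omega_1$. For large $N$, we have $JV_{1,k+1}=J\chi(x_{k+1})V_{1,k+1}$. We replace $\chi$ by $\chi P_n=\sum_{i\le n}|\chi e_i\rangle\langle e_i|$, acting on particle $k+1$. By \eqref{cs} and symmetry, the error is at most
\[
K\int_0^T\|(1-P_n)\chi\,\one(\cN_1\le M/3)\Psi_t\|\,\rho(t)\,dt .
\]
By Lemma \ref{local} (a) and (c), this vanishes when $N\to\infty$ and then $n\to\infty$.

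For fixed $n$, \eqref{pairlimit} applies after relabeling the particles. It gives the right side of \eqref{cubic}, with $\langle\omega_1,|u|^2u\rangle$ replaced by $\langle\omega_1P_n\chi u,u^2\rangle$. This quantity is bounded by $K\|u\|_4^2$ and tends to $\langle\omega_1,|u|^2u\rangle$ for $u\in L^4$. Dominated convergence and part (b) prove \eqref{cubic}.

\medskip\noindent\emph{Step 5: Proof of (c).}
We pass to the limit in \eqref{bbgky}, for smooth $J$. The terms with $h_t$ converge by part (a), and the terms with $NV$ converge by \eqref{cubic} and its complex conjugate. The result is \eqref{liouville} for
\[
\Gamma(u)=F(\sn(u))\prod_j\langle u,\xi_j\rangle\langle\omega_j,u\rangle .
\]
The first line of \eqref{bbgky} gives the derivative of the product, and the second gives the derivative of $F(\sn(u))$.

For $F(\sn(u))$ times a monomial in the coordinates which is not phase invariant, both sides of \eqref{liouville} vanish. Finally, a general $\Gamma$ as in (c) equals $F(\sn)\Gamma$ if $F=1$ on $[0,\epsilon/2]$. We approximate $\Gamma$ by polynomials in $C^1$ on the unit ball and use part (b). \qed

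\section{Proof of Theorem \ref{theo} (b)}

Fix a smooth, radial, compactly supported $W\le0$ with $a=-1$. We use the following theorem of Griesemer and Hofacker \cite{gh}, in the form recalled in \cite[Section 1.3]{fs}. For fixed $N$ and $c=4\pi/\ln(1/R)$, the operators
\[
\sum_j-\Delta_j+c\sum_{j<k}R^{-2}W\big((x_j-x_k)/R\big)
\]
converge to $H^{\mathcal E_W}$ in the norm resolvent sense as $R\to0$. The number $\mathcal E_W>0$ does not depend on $N$.

\begin{proof}
By scaling, the choice $c=4\pi/\ln(\ell/R)$ leads to the limit $H^{\mathcal E_W/\ell^2}$. Put $\ell_N=(\mathcal E_W/\mathcal E_N)^{1/2}$. Resolvent convergence implies strong convergence of the unitary groups, locally uniformly in time. For each $N$ we can therefore choose $R_N<\min(1/N,\ell_N)$ so small that, with $c_N=4\pi/\ln(\ell_N/R_N)$, the solution of \eqref{schroe} differs from $\exp(-itH^{\mathcal E_N})\Psi_0$ by at most $1/N$ in norm for $0\le t\le N$. For these parameters,
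\[
g_N=-\frac{4\pi N}{\ln\ell_N}=\frac{8\pi N}{\ln(\mathcal E_N/\mathcal E_W)}\to g<0 .
\]
Part (a) puts no lower bound on $R_N$, so it applies and proves the claim.
\end{proof}

\section{Appendix}

\subsection{The two-body problem}

The next lemma is a uniform version of the weak coupling expansion in two dimensions, see \cite{simon}.

\begin{lemma}\label{twobody}
For $z\notin[0,\infty)$ with $|z|\ge1$, let $D(z)=N^{-1}w(-2\Delta-z)^{-1}v$ on $L^2(\R^2)$. For large $N$, uniformly in $z$,
\[
\|D(z)\|\le C,\qquad b\,\|(1+D(z))^{-1}\|\le C\Big(b+\frac N{N+\ln|z|}\Big).
\]
For fixed $z$, we have $\langle v,(1+D(z))^{-1}w\rangle\to g$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Put $v_0=|W|^{1/2}$ and $w_0=\mathrm{sgn}(W)v_0$. After a unitary rescaling, $D(z)$ has the kernel
\[
\frac c{4\pi}\,w_0(y)\,K_0(k|y-y'|)\,v_0(y'),\qquad k=R\sqrt{-z/2},\quad \mathrm{Re}\,k>0 .
\]
The Bessel function satisfies $|K_0(s)-\ln_+(1/|s|)|\le C$ for $\mathrm{Re}\,s>0$. With $\ell=\ln_+(1/|k|)$, it follows that
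\[
D(z)=\frac{c\ell}{4\pi}|w_0\rangle\langle v_0|+c\,\mathsf R .
\]
The kernel of $\mathsf R$ is bounded by $Cv_0(y)(1+|\ln|y-y'||)v_0(y')$, so $\|\mathsf R\|\le C$. By \eqref{basic}, $c\le C/N$ and $c\ell\le C$. This proves the first bound.

Put $Q=(1+c\mathsf R)^{-1}$ and $\tilde a=\langle v_0,Qw_0\rangle=a+O(c)$. Then
\[
(1+D(z))^{-1}=Q-\frac{c\ell}{4\pi d(z)}\,Q|w_0\rangle\langle v_0|Q,\qquad d(z)=1+\frac{c\ell\tilde a}{4\pi}=1+\frac{ac\ell}{4\pi}+O(c),
\]
provided $d(z)\neq0$. If $a\ge0$ or $\ell=0$, then $|d(z)|\ge1/2$. If $\ell>0$, then
\[
d(z)=d_N-\frac{ac}{8\pi}\ln|z|+O(c).
\]
For $a<0$, this and \eqref{basic} give $|d(z)|\ge C^{-1}b\,(1+N^{-1}\ln|z|)$. The second bound follows.

For fixed $z$, we have $\ell>0$ for large $N$, and $d(z)=d_N(1+O(1/N))$. Hence $\langle v,(1+D(z))^{-1}w\rangle=b\tilde a/d(z)=g_N+O(1/N)$.
\end{proof}

\subsection{Three- and four-body kernels}

\begin{lemma}\label{kernels}
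The integral kernels $(|k|^2+|k'|^2-z)^{-1}$ and $(|k|^2+|k'|^2+k\cdot k'-z)^{-1}$ define operators on $L^2(\R^2)$ which are bounded uniformly in $z\notin\R$.
\end{lemma}

\begin{proof}
The first kernel only acts on radial functions. In the variable $s=|k|^2$ it becomes $\pi(s+s'-z)^{-1}$ on $L^2(0,\infty)$. Up to a reflection, this is a compression of the convolution with $\pi(s-z)^{-1}$, whose Fourier transform is bounded uniformly in $z$.

The second kernel preserves angular momentum. Let $r=|k|$, $s=|k'|$ and $Q_\pm=r^2+s^2\pm rs$. By the residue theorem, for every integer $m$,
\[
\Big|\int_0^{2\pi}\frac{e^{im\vartheta}\,d\vartheta}{r^2+s^2+rs\cos\vartheta-z}\Big|\le\frac{2\pi}{|Q_+-z|^{1/2}|Q_--z|^{1/2}} .
\]
One of the numbers $|Q_\pm-z|$ is at least $rs$. Passing from $L^2(r\,dr)$ to $L^2(dr)$ multiplies the kernel by $\sqrt{rs}$. It therefore suffices to bound
\[
\mathsf k(r,s)=|r^2+s^2+rs-E|^{-1/2}
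\]
on $L^2(\R)$, uniformly in $E=\mathrm{Re}\,z$. By scaling, we may assume $E\le0$ or $E=1$.

If $E\le0$, or if $E=1$ and $r^2+s^2\ge4$, then $\mathsf k\le C/(|r|+|s|)$, and Hilbert's inequality applies. It remains to treat $E=1$ on $[-2,2]^2$. Since $r^2+s^2+rs-1=(s+r/2)^2+\frac34r^2-1$,
\[
\|\mathsf k(r,\cdot)\|_{L^{3/2}}\le C\,\big|\tfrac34r^2-1\big|^{-1/6}.
\]
The right side belongs to $L^3(-2,2)$. By H\"older's inequality, $\mathsf k$ is bounded on $L^3(-2,2)$. It is symmetric, so it is also bounded on $L^{3/2}$, and by interpolation on $L^2$.
\end{proof}

\subsection{Proof of Lemma \ref{few}}

The unitary evolution of all degrees of freedom which do not appear in an estimate can be conjugated away. By complex conjugation and translation, we may assume $I=[0,|I|]$ and $t_0=0$.

\medskip\noindent\emph{The case $\Omega=0$.}
We prove (a) and (b) on intervals of any length and for all bounded, compactly supported $f,f'$, with constants $C\|f\|_2$ and $C\|f\|_2\|f'\|_2$.

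For $u$ with $\hat u\in C_c^\infty$ and $y\in\R^2$,
\[
(e^{2it\Delta}u)(y)=\frac1{4\pi}\int_0^\infty e^{-2its}\int_{S^1}e^{i\sqrt s\,\vartheta\cdot y}\,\hat u(\sqrt s\,\vartheta)\,d\vartheta\,ds .
\]
Plancherel's theorem in $t$ gives $\int|(e^{2it\Delta}u)(y)|^2dt\le C\|u\|^2$. We use this in the relative coordinate and integrate against $|f(y)|^2$. This proves the first bound in (a). The other two follow from Minkowski's inequality and duality.

Let $H$ be self-adjoint with retarded propagator $\cG_H$, and let $O,O'$ be bounded. The Fourier--Laplace transform in time turns $\cG_H$ into $-(H-z)^{-1}$. Plancherel's theorem with the weight $e^{-t/|I|}$ gives
\begin{equation}\label{transfer}
\|O\,\cG_HO'\|_{L^2_t\to L^2_t}\le e\sup_{\mathrm{Im}\,z=1/|I|}\|O(H-z)^{-1}O'\| .
\end{equation}

For (b), it suffices to take $\{i,j\}=\{1,2\}$ and $\{k,l\}=\{1,3\}$ or $\{3,4\}$. Put $S_y(x_1,x_3,\dots)=S(x_1,x_1-y,x_3,\dots)$. Then $\int\|S_y\|^2dy=\|S\|^2$ and
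\[
\widehat{f_{12}S}(k_1,k_2,\dots)=\frac1{2\pi}\int f(y)\,e^{iy\cdot k_2}\,\hat S_y(k_1+k_2,k_3,\dots)\,dy .
\]
An analogous formula holds for $f'_{kl}S'$. By density, we may take $\hat S_y$ and $\hat S'_{y'}$ bounded with compact support. Then $\langle f_{12}S,(\sum_j-\Delta_j-z)^{-1}f'_{kl}S'\rangle$ is an absolutely convergent integral over $y$, $y'$ and the momenta. Each of the two phase factors depends only on the arguments of the other function, and can be absorbed into it.

For $\{k,l\}=\{1,3\}$, fix $P=k_1+k_2+k_3$, and put $k=k_3-P/3$ and $k'=k_2-P/3$. Then $\hat S_y$ depends on $k$, $\hat S'_{y'}$ depends on $k'$, and
\[
\sum_j|k_j|^2=\tfrac13|P|^2+2\big(|k|^2+|k'|^2+k\cdot k'\big).
\]
For $\{k,l\}=\{3,4\}$, fix $k_1+k_2$ and $k_3+k_4$, and let $k$ and $k'$ be the relative momenta of the pairs $\{3,4\}$ and $\{1,2\}$. The kinetic energy is then a constant plus $2(|k|^2+|k'|^2)$. In both cases, Lemma \ref{kernels} and the Cauchy--Schwarz inequality bound the matrix element by
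\[
C\iint|f(y)||f'(y')|\,\|S_y\|\|S'_{y'}\|\,dy\,dy'\le C\|f\|_2\|f'\|_2\|S\|\|S'\| .
\]
Now (b) follows from \eqref{transfer}.

For (c) and (d), we remove the center of mass and put $\mathcal D=-N^{-1}w\,\cG v$. Lemma \ref{twobody} and \eqref{transfer} give $\|\mathcal D\|\le C$. Since $|w|=bv$, this proves (c). In (d) we have $(1+\mathcal D)w\Phi=w\Phi^0$. By the Duhamel formula and the resolvent identity,
\[
(1+\mathcal D)^{-1}=1+N^{-1}w\,\cG_{-2\Delta+V}\,v,\qquad (1+D(z))^{-1}=1-N^{-1}w(-2\Delta+V-z)^{-1}v .
\]
Hence Lemma \ref{twobody} and \eqref{transfer} give
\begin{equation}\label{inverse}
b\,\|(1+\mathcal D)^{-1}\|\le C\Big(b+\frac N{N+\ln(1/|I|)}\Big).
\end{equation}
Together with $\|w\Phi^0\|=b\|v\Phi^0\|$, this proves both claims in (d).

\medskip\noindent\emph{The case $\Omega>0$.}
For $|t|\le\tau_0$, the lens transform \cite{carles} reads
\[
e^{-ith^0}=\mathcal L_t\,e^{i\mathsf s(t)\Delta},\qquad \mathsf s(t)=\frac{\tan(2\Omega t)}{2\Omega}.
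\]
Here $\mathcal L_t$ is the unitary dilation by the factor $\cos(2\Omega t)\in[\frac12,1]$, followed by multiplication with a phase, and $1\le\dot{\mathsf s}\le4$. Conjugation with $\mathcal L_t$ replaces $f(y)$ by $f(\cos(2\Omega t)y)$. For admissible $f$, these functions are dominated by a single bounded, compactly supported function of $L^2$-norm at most $C$. So (a) and (b) follow from the case $\Omega=0$.

The center of mass still separates, and the relative motion is generated by $-2\Delta+\frac12\Omega^2|y|^2$. By Mehler's formula, its propagator has the kernel
\[
\frac{\Omega}{4\pi i\sin(2\Omega t)}\exp\Big(\frac{i\Omega}{4\sin(2\Omega t)}\big((|y|^2+|y'|^2)\cos(2\Omega t)-2y\cdot y'\big)\Big).
\]
For $|t|\le\tau_0$ and bounded $y,y'$, the prefactor and the phase differ by $O(|t|)$ from those of the free kernel $(8\pi it)^{-1}e^{i|y-y'|^2/(8t)}$. The difference of the two kernels is therefore bounded, and $\mathcal D$ changes by at most $CN^{-1}\|w\|_2\|v\|_2\le Cb/N$ in norm. Since $\|(1+\mathcal D)^{-1}\|\le C/b$ for $\Omega=0$, a Neumann series shows that \eqref{inverse} persists for large $N$. The bound $\|\mathcal D\|\le C$ also persists. This proves (c) and (d). \qed

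\end{document}
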